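# The commutator width of SL(2) over rings of S-integers

Claude

*Autonomous unpublished manuscript*

## Introduction.

The *commutator width* of a group $G$ is the least $n$ such that every element of $[G,G]$ is a product of $n$ commutators $[x,y]=xyx^{-1}y^{-1}$. Equivalently, every null-homologous loop in $BG$ bounds a surface of genus $n$. Finite non-abelian simple groups have width one ([LOST]). Analogous questions for $p$-adic and arithmetic groups are discussed in [AGKS], [GMS] and [KPV].

Throughout the paper $K$ is a number field and $S$ is a finite set of places containing the archimedean ones. We write $R$ for the ring of $S$-integers and put $\Gamma=SL(2,R)$.

For $R=\mathbf Z$ the commutator width of $\Gamma$ is infinite. If $R^*$ is infinite, then every element of $\Gamma$ is a product of boundedly many elementary matrices. This was shown by Cooke and Weinberger [CW] under the generalized Riemann hypothesis, and unconditionally by Carter, Keller and Paige (cf. [Mor]). Nine factors always suffice ([MRS]), eight suffice if $S$ contains a real or a finite place ([JZ]), and five suffice over $\mathbf Z[1/p]$ ([Vse]). These results imply that the commutator width is finite, but they do not determine it.

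The equation $[x,y]=g$ was studied by Ghosh, Meiri and Sarnak [GMS]. It leads to integral points on Markoff surfaces, and over $\mathbf Z[1/p]$ it can violate the local-to-global principle. We show that this difficulty disappears with two commutators.

**Theorem A** (Theorems 5.1 and 6.1). *Suppose that $R^*$ is infinite and that $S$ contains a real or a finite place. Then the commutator width of $SL(2,R)$ is exactly $2$.*

The theorem is unconditional. It covers $SL(2,\mathbf Z[1/N])$ for all $N>1$, and all Hilbert modular groups $SL(2,\mathcal O_K)$ with $K\ne\mathbf Q$. We are not aware of an earlier determination of the width for these families.

Our second result concerns subgroups of finite index.

**Theorem B** (Theorem 7.1). *Suppose that $R^*$ is infinite, and let $\Lambda$ be a subgroup of finite index in $SL(2,R)$. Then the products of two commutators of elements of $\Lambda$ contain a subgroup of finite index.*

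The rings with infinitely many units that Theorem A omits are the rings of integers of totally complex fields of degree at least $4$. For them the congruence kernel is non-trivial ([Se]). We prove Theorem B for these rings, but we do not determine their commutator width.

To prove Theorem A we cut a surface of genus two along a curve with triangular monodromy. (Over fields, cutting along curves with diagonalizable monodromy is used in [DJ, Section 11].) One handle turns a short product of elementary matrices into a triangular matrix. The conjugacy class of that matrix is controlled by a signed sum of the parameters of the product, modulo a fixed ideal. We show that this sum can be prescribed, first over finite local rings and then over $R$. The passage to $R$ refines the method of Morgan, Rapinchuk and Sury [MRS].

Part I contains the identities, Part II the arithmetic, and Part III the proofs of the theorems.

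## I. Identities.

The calculations in this part are valid over any commutative ring $A$. We use the matrices
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad l(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\quad h(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Conjugation by $w$ sends $u(x)$ to $l(-x)$ and $h(t)$ to $h(t^{-1})$. Conjugation by $h(t)$ sends $u(x)$ to $u(t^2x)$ and $l(y)$ to $l(t^{-2}y)$.

The *sum* of a word in the letters $u(x_i)$, $l(y_j)$ is $\sum x_i-\sum y_j$. It depends on the word, and not only on the matrix that the word represents. The same quantity appears in the computation of abelianizations in [Cohn].

### 1. Handles.

In any group, a conjugate of $Q$ times a conjugate of $Q^{-1}$ is a commutator:
$$XQX^{-1}\cdot YQ^{-1}Y^{-1}=[XQX^{-1},YX^{-1}].\tag{1.1}$$

**Lemma 1.1.** *For any $\beta,\gamma,\delta\in SL(2,A)$ there is a commutator $C$ such that*
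$$w\beta w^{-1}\cdot\gamma\cdot w\delta w^{-1}=C\cdot\delta\gamma\beta .$$

Proof. Put $Q=\beta w^{-1}\gamma$. By (1.1) the element
$$C=wQw^{-1}\cdot(\delta\gamma)Q^{-1}(\delta\gamma)^{-1}=w\beta w^{-1}\cdot\gamma\cdot w^{-1}\delta w\cdot(\delta\gamma\beta)^{-1}$$
is a commutator. Since $w^2$ is central, $w^{-1}\delta w=w\delta w^{-1}$. ◇

**Proposition 1.2.** *Let $\epsilon\in A^*$ and $\mathfrak n=(\epsilon^2-1)A$. Suppose that*
$$g=h(\epsilon^{2k+1})\,l(y_0)u(x_1)l(y_1)u(x_2)l(y_2),\qquad x\equiv x_1+x_2-y_0-y_1-y_2\pmod{\mathfrak n}.$$
*Then $g$ is the product of a commutator and a conjugate of $h(\epsilon)u(x)$.*

Proof. Conjugating by $l(y_2)$ we bring $g$ to the form
$$l(y)h(\epsilon^k)\cdot h(\epsilon^{k+1})u(x_1)\cdot l(y_1)\cdot u(x_2),\qquad y=y_2+\epsilon^{-4k-2}y_0 .$$
Apply Lemma 1.1 with
$$\beta=u(-y)h(\epsilon^{-k}),\qquad \gamma=h(\epsilon^{k+1})u(x_1),\qquad \delta=u(-y_1).$$
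It expresses our matrix as a commutator times $\delta\gamma\beta\,u(x_2)$. This last matrix has the form $h(\epsilon)u(x')$. Modulo $\mathfrak n$ the matrix $h(\epsilon)$ is scalar, so
$$x'\equiv x_1+x_2-y-y_1\equiv x\pmod{\mathfrak n}.$$
Finally,
$$u(r)\,h(\epsilon)u(x')\,u(-r)=h(\epsilon)\,u\big(x'+(\epsilon^{-2}-1)r\big),$$
so $h(\epsilon)u(x')$ is conjugate to $h(\epsilon)u(x)$. ◇

### 2. The sum of a word.

Let $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL(2,A)$ with $b\in A^*$, and let $s,z\in A^*$. Put
$$x_1=z,\qquad y_1=\frac{s-1}{z},\qquad x_2=\frac{b-z}{s},\qquad y_2=\frac{a-s}{b}.\tag{2.1}$$

**Lemma 2.1.** *There is a unique $y_0\in A$ with $g=l(y_0)u(x_1)l(y_1)u(x_2)l(y_2)$. The sum of this word is*
$$\Psi(g;s,z)=\Psi_0(g)+\frac{(s-1)(z-b)(zb+s-1)}{szb},\qquad\text{where}\quad \Psi_0(g)=b+\frac{2-\operatorname{tr}g}{b}.\tag{2.2}$$

Proof. The partial products of $u(x_1)l(y_1)u(x_2)l(y_2)$ have first rows $(1,z)$, $(s,z)$, $(s,b)$, $(a,b)$. The full product has lower right entry $1+y_1x_2$. Hence $y_0$ exists and equals $(d-1-y_1x_2)/b$. The sum is
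$$z+\frac{b-z}{s}-\frac{s-1}{z}+\frac{s+1-a-d}{b}+\frac{(s-1)(b-z)}{szb}
=\Psi_0(g)+(s-1)(z-b)\Big(\frac1s+\frac1{zb}-\frac1{szb}\Big).$$
This is (2.2). ◇

## II. Prescribing the sum.

In Section 3 we solve, modulo powers of primes, the equation on sums that Proposition 1.2 calls for. In Section 4 we lift words from a finite quotient of $R$ to $R$, at the cost of a diagonal factor.

### 3. Finite local rings.

A prime $\mathfrak p$ of $R$ will be called *small* if its residue field is $\mathbf F_2$ or $\mathbf F_3$. We put $\mathfrak a_{\mathfrak p}=\mathfrak p^2$ in the first case and $\mathfrak a_{\mathfrak p}=\mathfrak p$ in the second. The following characters are well known (cf. [Cohn]).

**Lemma 3.1.** *For a small prime $\mathfrak p$ there is a homomorphism $\chi_{\mathfrak p}\colon SL(2,R/\mathfrak a_{\mathfrak p})\to R/\mathfrak a_{\mathfrak p}$ that sends each word to its sum.*

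Proof. As $l(y)$ is conjugate to $u(-y)$, we only need a homomorphism with $u(x)\mapsto x$. The ring $R/\mathfrak a_{\mathfrak p}$ is $\mathbf F_3$, $\mathbf Z/4$ or $\mathbf F_2[T]/(T^2)$.

For the first two rings we use the classical homomorphism $SL(2,\mathbf Z)\to\mathbf Z/12$ with $u(1)\mapsto1$. It factors through $SL(2,\mathbf Z/12)=SL(2,\mathbf F_3)\times SL(2,\mathbf Z/4)$.

Over the third ring every element is uniquely of the form $(1+TX)g_0$, where $g_0\in SL(2,\mathbf F_2)\cong S_3$ and $X$ is a traceless matrix over $\mathbf F_2$. The function $\lambda(X)=X_{11}+X_{12}+X_{21}$ is invariant under conjugation by the generators $w$ and $u(1)$. Let $\operatorname{sgn}(g_0)\in\mathbf F_2$ be the parity of $g_0$. Then $\operatorname{sgn}(g_0)+T\lambda(X)$ is the required homomorphism. ◇

For the rest of this section $A=R/\mathfrak p^k$, where $\mathfrak p$ is any prime and $k\ge2$. We denote the maximal ideal of $A$ by $\mathfrak m$.

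A matrix in $SL(2,A)$ that is not scalar modulo $\mathfrak m$ is conjugate to one whose upper right entry is a unit. Indeed, if $c$ is a unit we conjugate by $w$. If $b,c\in\mathfrak m$, then $d-a$ is a unit, and conjugation by $u(1)$ produces the entry $b+d-a-c$.

**Lemma 3.2.** *Let $g\in SL(2,A)$ have upper right entry $b\in A^*$, and let $z\in A^*$. As $s$ runs through $1+\mathfrak m$, the sum $\Psi(g;s,z)$ takes every value in $\Psi_0(g)+(z-b)\mathfrak m$.*

Proof. Let $r\in\mathfrak m$. By (2.2), the value $\Psi_0(g)+(z-b)r$ is taken at $s=1+\sigma$ provided that
$$\sigma(zb+\sigma)=rzb(1+\sigma).$$
Modulo $\mathfrak m$ this equation has the simple root $\sigma=0$, so Hensel's lemma applies. ◇

**Proposition 3.3.** *Let $g\in SL(2,A)$. If $\mathfrak p$ is small, assume that $\chi_{\mathfrak p}(g)=0$. Then there exist $x\in A$, $s,z\in A^*$ and $Y,Z\in SL(2,A)$ such that*
$$g'=Y\,g\,Zu(x)Z^{-1}\,Y^{-1}$$
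*has invertible upper right entry and satisfies $\Psi(g';s,z)=x$.*

Proof. We denote the upper right entry of $g'$ by $b'$.

Case 1. The prime $\mathfrak p$ is small. Choose $x\in\{0,1\}$ so that $g\,u(x)$ is not scalar modulo $\mathfrak m$. Let $g'$ be a conjugate of $g\,u(x)$ with $b'\in A^*$. By Lemmas 2.1 and 3.1,
$$\Psi_0(g')\equiv\chi_{\mathfrak p}(g')=x\pmod{\mathfrak a_{\mathfrak p}}.$$
If the residue field is $\mathbf F_3$, put $z=-b'$. If it is $\mathbf F_2$, put $z=b'+\varpi$, where $\varpi$ generates $\mathfrak m$. In both cases $(z-b')\mathfrak m=\mathfrak a_{\mathfrak p}A$, and Lemma 3.2 provides $s$.

In the remaining cases the residue field has at least four elements.

Case 2. The matrix $g$ is not scalar modulo $\mathfrak m$. The assertion depends only on the conjugacy class of $g$, so we may assume that $b\in A^*$. Choose a unit $t$ such that $1-t^2$ is a unit. The matrix $l(-t^2x)$ is conjugate to $u(x)$. For $g'=g\,l(-t^2x)$ we have $b'=b$ and
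$$\Psi(g';1,1)=\Psi_0(g)+t^2x.$$
Thus $x=\Psi_0(g)/(1-t^2)$ works.

Case 3. We have $g\equiv1\pmod{\mathfrak m}$. Take $x=1$ and $g'=g\,u(1)$. Then $b'\equiv1$ and $\Psi_0(g')\equiv1$ modulo $\mathfrak m$. Choose a unit $z$ such that $z-b'$ is a unit, and apply Lemma 3.2.

Case 4. The residue characteristic is odd and $g\equiv-1\pmod{\mathfrak m}$. Take $x=-2$, $s=-1$, $z=1$ and $g'=g\,u(-2t^2)$, with a unit $t$ still to be chosen. The matrix $u(-2t^2)$ is conjugate to $u(x)$. We have $b'\equiv2t^2$ and $\operatorname{tr}g'\equiv-2$ modulo $\mathfrak m$. Formula (2.2) gives
$$\Psi(g';-1,1)=6-b'-\frac{\operatorname{tr}g'+2}{b'}.$$
So we need $b'(8-b')-\operatorname{tr}g'-2=0$. This is a polynomial equation in $t$, and modulo $\mathfrak m$ it reads $4t^2(4-t^2)=0$. The simple root $t=2$ lifts to a unit of $A$. ◇

### 4. Short division chains.

We say that a prime of $R$ has *degree one* if the completion of $R$ at this prime is $\mathbf Z_p$. By the Chebotarev theorem, every element of the Galois group of a finite Galois extension of $K$ is a Frobenius element for infinitely many primes of degree one.

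We use the existence theorem of class field theory in the following form (cf. [Neu, Chapter VI]).

**Fact 4.1.** *Let $\mathfrak c\ne0$ be an ideal of $R$. For each $v\in S$ let $V_v\subset K_v^*$ be an open subgroup of finite index. There is a finite abelian extension $H/K$, unramified at the primes of $R$ not dividing $\mathfrak c$, with the following properties.*

*(a) Every $v\in S$ with $V_v=K_v^*$ splits completely in $H$.*

*(b) Given $\alpha\in(R/\mathfrak c)^*$ and cosets $\xi_vV_v$, there is $\tau\in\operatorname{Gal}(H/K)$ with the following property. A prime of $R$ not dividing $\mathfrak c$ has Frobenius $\tau$ if and only if it has a generator that is congruent to $\alpha$ and lies in $\xi_vV_v$ for all $v\in S$.*

Let $\mu$ be the number of roots of unity in $K$. When all places of $S$ are complex, we also need the reciprocity law for the $\mu$-th power residue symbol (cf. [BMS, Appendix]). Let $a\equiv1\pmod{\mu^3}$, let $f\in R$ be non-zero and prime to $a$, and let $\mathfrak f$ be the part of $fR$ prime to $\mu$. Then $a$ is a $\mu$-th power at every place dividing $\mu$, and the law reads
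$$(f/a)_\mu=(a/\mathfrak f)_\mu.\tag{4.1}$$

The idea of the next proof comes from [MRS]: one uses powers of primes of degree one and chooses the exponents last. What we add is control of both intermediate entries modulo a given ideal, in a chain of three steps.

**Theorem 4.2.** *Let $\mathfrak n\neq0$ be an ideal of $R$, and let $\eta\in R^*$ have infinite order. Let $a,b,z_0\in R$, where $b\ne0$, $a$ is prime to $b\mathfrak n$, and $z_0$ is prime to $\mathfrak n$. Assume one of the following:*

*(i) $S$ contains a real or a finite place $v$;*

*(ii) all places of $S$ are complex, $\mathfrak n\subset\mu^3R$, $a\equiv1\pmod{\mathfrak n}$ and $(b/a)_\mu=1$.*

*Then there are non-zero $s,z\in R$ and an integer $k$ such that*
$$s\equiv a\ \ (\mathrm{mod}\ b\mathfrak n),\qquad z\equiv z_0\ \ (\mathrm{mod}\ \mathfrak n),\qquad z\equiv b\ \ (\mathrm{mod}\ s),\qquad s\equiv\eta^k\ \ (\mathrm{mod}\ z).$$

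Proof. Put $M=2\,|(R/b\mathfrak n)^*|$. We shall find $s$ and $z$ in the form $q^m$ and $\pi^e$, where $q$ and $\pi$ generate primes of degree one.

Step 1. The prime $q$. By Fact 4.1 there is $q\equiv a\pmod{b\mathfrak n}$ that generates a prime of degree one, with residue characteristic $p_1\nmid M$. In case (i) we require in addition that $q<0$ at $v$ if $v$ is real, and that $v(q)\equiv1\pmod M$ if $v$ is finite.

Since $R/q^2\cong\mathbf Z/p_1^2$, we can pick $b_1\equiv b\pmod q$ with $b_1^{p_1-1}\not\equiv1\pmod{q^2}$. Apply Fact 4.1 with $\mathfrak c=q^2\mathfrak n$ and with no condition at the places of $S$. We get a field $H$, in which all places of $S$ split completely, and an element $\tau\in\operatorname{Gal}(H/K)$. The primes with Frobenius $\tau$ have generators $\pi$ with
$$\pi\equiv b_1\pmod{q^2},\qquad \pi\equiv z_0\pmod{\mathfrak n}.\tag{4.2}$$

Step 2. A tower of radicals. Choose $q_j\in\overline K$ with $q_0=q$ and $q_{j+1}^M=q_j$, and let $L=\bigcup_jK(q_j)$. The extension $K(q_j)/K$ has degree $M^j$ and is totally ramified at $qR$. The roots of unity of order dividing a power of $M$ generate an extension of $K$ that is unramified at $qR$. This cyclotomic extension therefore meets $L$ in $K$.

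We claim that $\tau$ is trivial on $E=L\cap H$. Let $n=[E:K]$, and choose $j$ with $E\subset K(q_j)$. Put $\rho=q_j^{M^j/n}$. The norm of $q_j$ from $K(q_j)$ to $E$ equals $\zeta\rho$, where $\zeta$ is an $M^j$-th root of unity. As $\zeta\in L$, we have $\zeta\in K$, and so $\rho\in E$. Since $\rho^n=q$ and $X^n-q$ is irreducible, $E=K(\rho)$.

In case (i) the place $v$ splits completely in $E$, so $X^n-q$ has $n$ roots in $K_v$. If $v$ is real, then $q<0$ forces $n=1$. If $v$ is finite, then $n$ divides both $v(q)$ and $M^j$, and again $n=1$.

In case (ii) we use that $E/K$ is Galois. It contains the $n$-th roots of unity, which must then lie in $K$, so $n$ divides $\mu$. Take a prime $\pi R$ with $\pi$ as in (4.2), and let $\mathfrak b$ be the part of $bR$ prime to $\mu$. By (4.1),
$$(q/\pi)_\mu=(\pi/q)_\mu=(b/q)_\mu=(q/\mathfrak b)_\mu=(a/\mathfrak b)_\mu=(b/a)_\mu=1.$$
Hence $\pi R$ splits completely in $E$. The claim follows in both cases.

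Step 3. The prime $\pi$. By the claim, the elements of $\operatorname{Gal}(\overline K/L)$ that restrict to $\tau$ form a coset of an open subgroup. This coset has positive Haar measure. For each prime $\ell\mid M$, the elements of $\operatorname{Gal}(\overline K/L)$ that fix all $\ell$-power roots of unity form a closed subgroup. By Step 2 this subgroup has infinite index, and hence measure zero.

So there are $\sigma\in\operatorname{Gal}(\overline K/L)$ and $j\ge1$ such that $\sigma|_H=\tau$, and such that $\sigma$ moves some $\ell^j$-th root of unity for every prime $\ell\mid M$.

Consider the finite Galois extension of $K$ generated by $H$, by $q_j$ and by the $M^j$-th roots of unity. Choose a prime of $R$ of degree one that is unramified in this extension and admits $\sigma$ as a Frobenius element. We require that it does not divide $q\mathfrak n$, and that its residue characteristic $p$ does not divide $M$. This prime has a generator $\pi$ satisfying (4.2).

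Since $\sigma$ fixes $q_j$, the residue of $q$ is an $M^j$-th power in $(R/\pi)^*=\mathbf F_p^*$. Moreover $\ell^j\nmid p-1$ for every prime $\ell\mid M$. It follows that the order $f$ of $q$ modulo $\pi$ is prime to $M$.

Step 4. The exponents. The completion of $R$ at $\pi$ is $\mathbf Z_p$. The closure of $\langle\eta\rangle$ in $\mathbf Z_p^*$ is infinite, so it contains $1+p^r\mathbf Z_p$ for some $r\ge 1$. Choose $m>0$ with
$$m\equiv1\pmod M,\qquad m\equiv0\pmod{fp^r},$$
and put $s=q^m$. Then $s\equiv a\pmod{b\mathfrak n}$, and $s$ lies in the closure of $\langle\eta\rangle$.

The completion of $R$ at $q$ is $\mathbf Z_{p_1}$, where $p_1$ is odd and prime to $M$. By (4.2), the element $\pi^{M(p_1-1)}$ topologically generates $1+p_1\mathbf Z_{p_1}$, and this group contains $b/\pi$. Hence there is a positive integer $e\equiv1\pmod M$ with $\pi^e\equiv b\pmod{q^m}$.

Put $z=\pi^e$. Then $z\equiv b\pmod s$ and $z\equiv z_0\pmod{\mathfrak n}$. Finally, $s$ lies in the closure of $\langle\eta\rangle$, so $s\equiv\eta^k\pmod{\pi^e}$ for some $k$. ◇

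**Corollary 4.3.** *Suppose that $S$ contains a real or a finite place. Let $\mathfrak n$ be a non-zero proper ideal of $R$, and let $\eta\equiv1\pmod{\mathfrak n}$ be a unit of infinite order. Let $g\in\Gamma$ be such that its reduction $\bar g$ modulo $\mathfrak n$ has invertible upper right entry, and let $\bar s,\bar z\in(R/\mathfrak n)^*$. Then*
$$g=h(\eta^k)\,l(y_0)u(x_1)l(y_1)u(x_2)l(y_2)$$
*for some integer $k$ and some word whose sum reduces to $\Psi(\bar g;\bar s,\bar z)$.*

Proof. Let $(a,b)$ be the first row of $g$. Then $b$ is non-zero and prime to $\mathfrak n$. Choose $a'\equiv a\pmod b$ that lifts $\bar s$. Apply Theorem 4.2 to $a'$, $b$ and a lift $z_0$ of $\bar z$. The elements
$$x_1=z\eta^{-k},\qquad y_1=\frac{s-\eta^k}{z},\qquad x_2=\frac{b-z}{s},\qquad y_2=\frac{a-s}{b}$$
lie in $R$. The matrix $g\,l(-y_2)u(-x_2)l(-y_1)u(-x_1)$ has first row $(\eta^k,0)$, so it equals $h(\eta^k)l(y_0)$ for some $y_0\in R$.

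Modulo $\mathfrak n$ the factor $h(\eta^k)$ is trivial, and the four parameters reduce to (2.1). Thus our word reduces to the word of Lemma 2.1. ◇

## III. Commutator width.

We prove the upper bound of Theorem A in Section 5 and the lower bound in Section 6. Theorem B is proved in Section 7.

### 5. Two commutators suffice.

**Theorem 5.1** (Theorem A, upper bound). *Suppose that $R^*$ is infinite and that $S$ contains a real or a finite place. For $g\in\Gamma$ the following are equivalent:*

*(a) $g\in[\Gamma,\Gamma]$;*

*(b) $\chi_{\mathfrak p}(g)=0$ for every small prime $\mathfrak p$;*

*(c) $g$ is a product of two commutators in $\Gamma$.*

Proof. Only the implication from (b) to (c) needs an argument. Choose a unit $\epsilon$ of infinite order, and put $\mathfrak n=(\epsilon^2-1)R$. After replacing $\epsilon$ by a power we may assume that $\mathfrak n\ne R$.

Apply Proposition 3.3 modulo a high power of each prime dividing $\mathfrak n$. Combine the solutions by the Chinese remainder theorem and reduce them modulo $\mathfrak n$. The map $\Gamma\to SL(2,R/\mathfrak n)$ is onto, because its target is generated by elementary matrices. We thus obtain $x\in R$, $Y,Z\in\Gamma$ and $\bar s,\bar z\in(R/\mathfrak n)^*$ with the following property. The reduction $\bar g'$ of $Yg\,Zu(x)Z^{-1}Y^{-1}$ has invertible upper right entry, and
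$$\Psi(\bar g';\bar s,\bar z)\equiv x\pmod{\mathfrak n}.$$

Now put
$$P=h(\epsilon)u(x),\qquad g_1=Y\,g\,ZPZ^{-1}\,Y^{-1}.$$
Since $h(\epsilon)$ is scalar modulo $\mathfrak n$, the matrix $h(\epsilon)^{-1}g_1$ reduces to $\bar g'$. We apply Corollary 4.3 to this matrix, with $\eta=\epsilon^2$. The result is an expression
$$g_1=h(\epsilon^{2k+1})\,l(y_0)u(x_1)l(y_1)u(x_2)l(y_2),$$
in which the sum of the word is congruent to $x$ modulo $\mathfrak n$.

By Proposition 1.2, $g_1$ is a commutator times a conjugate of $P$. So is its conjugate $g\,ZPZ^{-1}$. Therefore
$$g=C\cdot XPX^{-1}\cdot ZP^{-1}Z^{-1}$$
for some commutator $C$ and some $X\in\Gamma$. By (1.1), this is a product of two commutators. ◇

### 6. One commutator does not suffice.

The obstruction below comes from quadratic reciprocity, as does the one in [GMS]. It applies to every ring of $S$-integers.

**Theorem 6.1** (Theorem A, lower bound). *There is $g\in\Gamma$ that is not a commutator, although $\chi_{\mathfrak p}(g)=0$ for every small prime $\mathfrak p$.*

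Proof. By Fact 4.1 we can choose $b\equiv1\pmod{24}$ that generates a prime of $R$. Let $\lambda\in R$ be a non-square modulo $b$. By Fact 4.1 again, we can choose a generator $D$ of another prime such that
$$D\equiv1\pmod{24},\qquad \lambda D\equiv(\lambda-1)^2\pmod b,\qquad D\in K_v^{*2}\ \text{ for all }v\in S.$$
The second congruence shows that there is a matrix
$$g=\begin{pmatrix}\lambda&b\\c&2+D-\lambda\end{pmatrix}\in\Gamma .$$
For a small prime $\mathfrak p$, Lemmas 2.1 and 3.1 give $\chi_{\mathfrak p}(g)=b-D/b=0$.

The element $D$ is a square at all places of $S$ and at all dyadic places. It is a non-square modulo $b$. By the product formula for the Hilbert symbol $(b,D)$, it follows that
$$b\ \text{ is not a square modulo } D.\tag{6.1}$$

Next, let $N$ be any traceless matrix over $R$ with $\det N=-D$, and suppose that $N_{12}\not\equiv0\pmod D$. We have $N_{11}^2+N_{12}N_{21}=D$, so $D$ is a non-zero square modulo every prime dividing $N_{12}$. The product formula for $(N_{12},D)$ now shows that
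$$N_{12}\ \text{ is a square modulo } D.\tag{6.2}$$

Suppose that $g=[X,Y]$ with $X,Y\in\Gamma$, and put
$$N=XY-YX=(g-1)YX.$$
The three matrices $N$, $NX$, $NY$ are traceless and have determinant $2-\operatorname{tr}g=-D$.

We reduce modulo $D$. There $g-1$ is nilpotent of rank one. Let $\mathcal L$ be its image, which is also its kernel. The matrix $N$ is nilpotent with image $\mathcal L$, so its kernel is $\mathcal L$ too. Since $\operatorname{tr}NX=\operatorname{tr}NY=0$, both $X$ and $Y$ preserve $\mathcal L$. Let $\alpha$ and $\beta$ be the scalars by which they act on the quotient by $\mathcal L$. Then
$$N\equiv\alpha\beta\,(g-1),\qquad NX\equiv\alpha^2\beta\,(g-1),\qquad NY\equiv\alpha\beta^2\,(g-1).$$
By (6.2), each of $\alpha\beta b$, $\alpha^2\beta b$, $\alpha\beta^2b$ is a square modulo $D$. So is their product $\alpha^4\beta^4b^3$. This contradicts (6.1). ◇

Under the hypotheses of Theorem 5.1 this element $g$ lies in $[\Gamma,\Gamma]$. Theorem A follows.

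### 7. Subgroups of finite index.

A subgroup of finite index need not contain $w$. In place of Lemma 1.1 we use the commutator form of Wicks [Wi]:
$$\alpha\beta\gamma=[\alpha\beta,\gamma\alpha^{-1}]\cdot\gamma\beta\alpha.\tag{7.1}$$

When all places of $S$ are complex, we also need Kubota's theorem ([Kub]; cf. [BMS]). It states that the map sending a matrix with first row $(a,b)$ to $(b/a)_\mu$ is a homomorphism on some principal congruence subgroup of $\Gamma$. For $b=0$ the symbol is read as $1$.

**Theorem 7.1** (Theorem B). *Suppose that $R^*$ is infinite, and let $\Lambda\subset\Gamma$ be a subgroup of finite index. There is a subgroup $\Lambda'\subset\Lambda$ of finite index, each element of which is a product of two commutators in $\Lambda$.*

Proof. Choose an integer $n\ge1$ such that $\Lambda$ contains all $n$-th powers in $\Gamma$. Let $\epsilon$ be the $n$-th power of a unit of infinite order. Then $\Lambda$ contains $u(nR)$, $l(nR)$ and $h(\epsilon)$. Put
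$$\nu=\big(n\mu(\epsilon^2-1)\big)^{3\mu},\qquad \mathfrak n=\nu^2R,$$
and choose a unit $\eta\equiv1\pmod{\mathfrak n}$ of infinite order.

Let $\Lambda'$ consist of the elements of $\Lambda$ that are congruent to $1$ modulo $\mathfrak n$. If all places of $S$ are complex, we intersect this group with the kernel of Kubota's homomorphism.

Let $g\in\Lambda'$ have first row $(a,b)$, and suppose first that $b\ne0$. We apply Theorem 4.2 to $a$, $b/\nu$ and $z_0=1$. In the complex case hypothesis (ii) holds, because $\nu$ is a $\mu$-th power. Put $\theta=\eta^k$. The difference $s-\theta$ is divisible by the coprime elements $z$ and $\nu^2$, and hence by their product. Consequently, each arrow in
$$(a,b)\to(s,b)\to(s,\nu z)\to(\theta,\nu z)\to(\theta,\nu)\to(1,\nu)\to(1,0)$$
is right multiplication by an element of $l(\nu R)$ or of $u(\nu R)$, alternately.

If $b=0$, then $a$ is a unit, and we use the shorter chain $(a,0)\to(a,\nu)\to(1,\nu)\to(1,0)$.

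In both cases the matrix at the end of the chain lies in $l(\nu R)$. Thus $g$ is conjugate in $\Lambda$ to a product
$$u_1l_1u_2l_2u_3l_3,\qquad u_i\in u(\nu R),\quad l_i\in l(\nu R).$$
Apply (7.1) with $\alpha=l_1$, $\beta=u_2l_2$, $\gamma=u_3$. It shows that this product is a commutator in $\Lambda$ times
$$u_1u_3u_2\,l_2l_1l_3=u(x)h(\epsilon)\cdot h(\epsilon)^{-1}l(y),$$
for some $x,y\in\nu R$.

Both $x$ and $y$ are divisible by $n(\epsilon^2-1)$. Hence $u(x)h(\epsilon)$ is conjugate to $h(\epsilon)$ by an element of $u(nR)$, and $h(\epsilon)^{-1}l(y)$ is conjugate to $h(\epsilon)^{-1}$ by an element of $l(nR)$. By (1.1), their product is a commutator in $\Lambda$. ◇
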